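\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathbb D}\newcommand{\W}{\mathbb W}\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}\newcommand{\cG}{\mathcal G}\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}\newcommand{\cJ}{\mathcal J}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\gp}{\mathfrak p}\newcommand{\gm}{\mathfrak m}\newcommand{\rb}{\bar r}
\newcommand{\Gp}{G_{E_\gp}}\newcommand{\oo}{\mathrm{ord}}
\newcommand{\HdR}{H_{\mathrm{dR}}}\newcommand{\Het}{H_{\mathrm{et}}}
\newcommand{\Dc}{D_{\mathrm{cris}}}\newcommand{\Ac}{A_{\mathrm{cris}}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\hw}{hw}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\val}{val}\DeclareMathOperator{\Tr}{Tr}
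\newtheorem{ithm}{Theorem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{subsection}

\begin{document}
\title{Companion forms in singular weight on unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the weight one companion forms theorem to compact unitary Shimura varieties of every signature $(a,b)$. Let $p$ be a large prime, split in an imaginary quadratic field $E$. We prove (under large image and genericity hypotheses) that if an ordinary modular representation $\rb:G_E\to\GL_{a+b}(\overline\F_p)$ has, at $p$, a two-dimensional block which is unramified up to twist, then it arises from a mod $p$ automorphic form of the corresponding singular weight. The proof uses neither $q$-expansions nor multiplicity one, and the block need not be $p$-distinguished.
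\end{abstract}
\maketitle

\section{Introduction}

The weight one part of Serre's conjecture \cite{Ed92} predicts that a modular mod $p$ representation of $G_\Q$ which is unramified at $p$ comes from a mod $p$ form of weight one. Gross \cite{Gro90} and Coleman--Voloch \cite{CV92} proved this for odd $p$. For Hilbert modular forms it was proved by Gee and Kassaei \cite{GK13} when $p$ is unramified in the totally real field, and by Kassaei \cite{Kas17} in general, assuming a Taylor--Wiles hypothesis and that Frobenius has distinct eigenvalues. They construct several eigenforms of weight $p$, and find a combination of them which is divisible by the Hasse invariant. The forms can be compared because the Hecke eigenvalues of an eigenform determine its $q$-expansion.

In higher rank, weight one is replaced by the singular weights attached to holomorphic limits of discrete series, in which two Hodge--Tate weights coincide. Companion forms of \emph{regular} weight were constructed by Gee and Geraghty \cite{GG12}. Passing from these to a singular weight is a different problem, since eigenvalues no longer determine a form. In characteristic zero, Boxer, Calegari, Gee and Pilloni \cite{BCGP25} met this difficulty for $\mathrm{GSp}_4$, and overcame it using ideas of Pan \cite{Pan22}. In characteristic $p$, the literature we know starts from a form of singular weight and studies its Galois representation; see \cite{CG20}, \cite{Son26}. In this paper we construct the form from the Galois representation, for unitary groups of any rank and any signature.

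Let $n=a+b$ with $a,b\ge1$. Let $X$ be one of Kottwitz's compact unitary Shimura varieties of signature $(a,b)$ over an imaginary quadratic field $E$. The terms in the following theorem are defined in \S\ref{ss:lift} and \S\ref{ss:tame}.

\begin{ithm}\label{thm:intro}
Let $p=\gp\bar\gp$ be split in $E$, and sufficiently large in terms of $n$ and $E$. Let $\rb:G_E\to\GL_n(\overline\F_p)$ be ordinarily modular, with image containing $\SL_n(\F_p)$. Let
\[h_1>\dots>h_a=h_{a+1}>\dots>h_n\ge0\]
be integers with $h_i-h_{i+1}\ge3$ for $i\ne a$. Suppose that $\rb|_{\Gp}$ is block upper triangular, with diagonal blocks
\[\bar\chi_n,\ \dots,\ \bar\chi_{a+2},\ \bar\sigma,\ \bar\chi_{a-1},\ \dots,\ \bar\chi_1,\]
where the characters $\bar\chi_i\bar\varepsilon^{\,h_i}$ and the two-dimensional representation $\bar\sigma\otimes\bar\varepsilon^{\,h_a}$ are unramified. Suppose also that no ratio of two constituents of $\rb|_{\Gp}$ is the cyclotomic character $\bar\varepsilon$.

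Then $\rb$ arises from a mod $p$ eigenform on $X$ of level prime to $p$, in the singular weight corresponding to $(h_1,\dots,h_n)$.
\end{ithm}

When $n=2$ this is Gross's theorem for Shimura curves. The position of the block $\bar\sigma$ dictates the signature, so all signatures are needed to account for all positions. Frobenius may act on $\bar\sigma$ with equal eigenvalues, and even as a scalar. The condition on the differences $h_i-h_{i+1}$ does not restrict $\rb$, which only determines them modulo $p-1$, but it does exclude the scalar weights when $n>2$. We do not control the level away from $p$, and we do not address the converse.

Our method is to approximate. Using \cite{FKP21}, we find an infinite sequence of characteristic zero eigenforms $f_\nu$, of one regular weight and of growing level, whose Galois representations lift $\rb$ and come closer and closer to splitting on the block $\bar\sigma$. The crystalline comparison theorem then shows that a certain combination of Frobenius translates of $f_\nu$ is exact modulo higher and higher powers of $p$. The main point is that the denominators in the comparison theorem, and the poles of the primitives, are bounded independently of the level. We compare $f_\nu$ with its primitive on a partial Igusa tower, which carries a $p$-divisible group of height two and a theta operator. This yields an element in the kernel of theta with small poles. Its image under the Cartier operator has singular weight, and we show that it descends to $X$.

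Several ingredients have well-known sources. The link between local splitting and exactness in de Rham cohomology comes from \cite{CV92}, \cite{Col96} and \cite{BE10}. The partial Igusa tower is modelled on Pilloni's Klingen tower \cite{Pil20}. Lemma \ref{lem:poles}(3) extends a theorem of Katz \cite{Kat77}, and Proposition \ref{prop:descent} adapts the contraction argument of Hida theory \cite{Hid02}.

\section{Modularity lifting in regular weight}
\subsection{}\label{ss:lift}
Throughout, $\cO$ is the ring of integers of a large finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $\F$, and $\val(p)=1$. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $-1$. Put $d=ab$. We assume that $p>\max(d,2n+2)$, and that $p$ is large enough for Theorem \ref{thm:FKP}. Given $h$ as in Theorem \ref{thm:intro}, define weights $\lambda,\mu\in\Z^n$ by
\[\lambda_i=h_i-(n-i),\qquad \mu_i=\begin{cases}\lambda_i+p-1&i\le a,\\ \lambda_i&i>a,\end{cases}\]
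and put $k_i=\mu_i+n-i$. Thus $\lambda_a-\lambda_{a+1}=-1$ and $\mu_a-\mu_{a+1}=p-2$, while all other consecutive differences in $\lambda$ and $\mu$ are at least $2$. The weights $\lambda$ and $\mu$ are the analogues of weights $1$ and $p$.

Let $B$ be a central division algebra of degree $n$ over $E$, with an involution of the second kind, and let $G/\Q$ be its unitary similitude group. We assume that $G$ has signature $(a,b)$ and is quasi-split at the primes which do not split in $E$. We also assume that $B$ splits above $p$, and that it is split or a division algebra at each place.

If $\Pi$ is a regular algebraic, conjugate self-dual, cuspidal representation of $\GL_n(\mathbb A_E)$, we write $r_\Pi$ for its Galois representation, so that $r_\Pi^c\cong r_\Pi^\vee\varepsilon^{1-n}$. We call $\rb$ \emph{ordinarily modular} if $\rb\cong\rb_\Pi$ for such a $\Pi$ which is ordinary at $p$ and square integrable wherever $B$ ramifies.

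The next result is \cite[Theorem A]{FKP21}, for the group $(\GL_n\times\GL_1)\rtimes\Z/2$ over $\Q$.

\begin{thm}\label{thm:FKP}
Let $p$ be sufficiently large, and let $\rb|_{G_{E(\zeta_p)}}$ be irreducible. Let $r'$ be a geometric lift of $\rb$ with an odd polarization $r'^c\cong r'^\vee\varepsilon^{1-n}$. Let $\rho$ be a regular crystalline lift of $\rb|_{\Gp}$ with determinant $\det r'|_{\Gp}$, and let $S$ be a finite set of places prime to $p$.

Then, after one enlargement of $\cO$, there is for every $\nu$ a geometric polarized lift $r_\nu:G_E\to\GL_n(\cO)$ of $\rb$, with the same determinant and multiplier as $r'$, such that:
\begin{itemize}
\item $r_\nu|_{\Gp}$ is crystalline with the same weights as $\rho$, and is congruent modulo $\varpi^\nu$ to a conjugate of $\rho$;
\item at each place of $S$, $r_\nu$ and $r'$ lie on a common component of the local lifting space.
\end{itemize}
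\end{thm}

\begin{cor}\label{cor:lifts}
Let $\rb$ be as in Theorem \ref{thm:intro}. There is an ordinary crystalline lift $\rho$ of $\rb|_{\Gp}$ of weights $k_1>\dots>k_n$, and there is a sequence $\Pi_\nu$ of regular algebraic, conjugate self-dual, cuspidal representations, such that:
\begin{enumerate}
\item the subquotient of $\rho[1/p]$ of weights $k_a,k_{a+1}$ is a direct sum of two characters;
\item if $\gamma_i$ is the Frobenius eigenvalue of valuation $k_i$ on $\Dc(\rho)$, then $\val(p^{1-p}\gamma_a/\gamma_{a+1}-1)<1$;
\item $\Pi_\nu$ is unramified and ordinary at $p$, with weights $k_i$ at $\gp$, and is square integrable wherever $B$ ramifies;
\item the $r_\nu=r_{\Pi_\nu}$ are lifts of $\rb$ to a fixed $\cO$, their determinant is independent of $\nu$, and in suitable bases $r_\nu|_{\Gp}$ converges to $\rho$.
\end{enumerate}
\end{cor}

\begin{proof}
Take $\cO$ ramified. Lift the constituents of $\bar\sigma\otimes\bar\varepsilon^{\,h_a}$ to unramified characters $\psi,\psi'$ whose values on Frobenius differ by a unit or by a uniformizer. Then $\psi\varepsilon^{-k_a}\oplus\psi'\varepsilon^{-k_{a+1}}$ has a lattice lifting $\bar\sigma$. If $\bar\sigma$ is semisimple, take the direct sum. If not, take the pairs $(x,y)$ with $x\equiv y\bmod\varpi$; the resulting nonsplit extension is unramified up to twist because $\varepsilon^{p-1}\equiv1\bmod\varpi^2$.

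Lift each $\bar\chi_i$ to an unramified twist of $\varepsilon^{-k_i}$. The obstructions to lifting the extensions between the blocks vanish by local duality, as no ratio of constituents is $\bar\varepsilon$. The weights of distinct blocks differ by at least $2$, so $H^1=H^1_f$ for these extensions. We get a crystalline $\rho$ satisfying (1) and (2).

Write $\rb=\rb_\Pi$. By \cite[Lemma 4.1.6]{CHT08}, $\det\rb$ has a lift $\phi$ with $\phi\phi^c=\varepsilon^{n(1-n)}$ which agrees with $\det\rho$ on inertia at $\gp$. Put $r'=r_\Pi\otimes(\phi/\det r_\Pi)^{1/n}$, using the root congruent to $1$. Twist $\rho$ by an unramified character congruent to $1$, so that its determinant becomes $\phi|_{\Gp}$. Now apply Theorem \ref{thm:FKP}, with $S$ containing the places where $B$ ramifies.

Crystalline Frobenius eigenvalues vary continuously \cite[Theorem 2.5.5]{Kis08}, so $r_\nu$ is ordinary for large $\nu$. It is then automorphic of level prime to $p$, by the ordinary automorphy lifting theorem \cite[Theorem 2.4.1]{BGGT14}. At the places of $S$, the representations $r_\nu$ and $r'$ are generic and lie on one component. They therefore have the same inertial type and monodromy \cite[Lemmas 1.3.2, 1.3.4]{BGGT14}, which gives the square integrability.
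\end{proof}

\section{Unitary Shimura Varieties And Modular Forms}

\subsection{Shimura varieties of tame level}\label{ss:tame}
Fix a neat level $K_0$, hyperspecial at $p$. All levels $K$ will be contained in $K_0$ and hyperspecial at $p$. The Shimura variety of $G$ has a smooth projective model $X=X_K$ over $\cO_{E,\gp}=\Z_p$, of relative dimension $d$, and $X_K\to X_{K_0}$ is finite \'etale \cite{Kot92a}. We also write $X$ for its formal completion. Coefficients in $\cO$ are added by tensoring over $\Z_p$, and are usually left out of the notation.

The $\gp$-part of the universal abelian scheme gives, by Morita equivalence, a $p$-divisible group $\cG$ of height $n$ and dimension $a$. At each point, $X$ is its universal deformation space. Let $\D$ be its contravariant Dieudonn\'e bundle, and $\omega=\omega_\cG\subset\D$ the Hodge filtration. The bundle $\det\omega$ is ample, so the ordinary locus $X^\oo$ is affine. Its complement in the special fibre is the Hasse divisor. At a generic point of this divisor, $\cG$ has multiplicative height $a-1$ and \'etale height $b-1$.

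For $\kappa\in\Z^n$ with $\kappa_1\ge\dots\ge\kappa_a$ and $\kappa_{a+1}\ge\dots\ge\kappa_n$, put
\[\cW_\kappa=S_{(\kappa_1,\dots,\kappa_a)}(\omega)\otimes S_{(\kappa_{a+1},\dots,\kappa_n)}(\D/\omega).\]
Here $S$ is the Schur functor, given by sections of a line bundle on the flag variety.

\begin{defn}
The space of modular forms of weight $\kappa$ and level $K$ over a $\Z_p$-algebra $R$ is
\[M_\kappa(K,R)=H^0(X_K\otimes R,\ \Omega^d\otimes\cW_\kappa).\]
The singular weight corresponding to $h$ is $\lambda$.
\end{defn}

For example, if $n=2$ and $h=(1,1)$, then $\Omega^1\otimes\cW_\lambda=\omega$, and we recover weight one.

Let $\T$ be the Hecke algebra over $\cO$ at the good split primes other than $p$, and let $\gm\subset\T$ be the maximal ideal attached to $\rb$. We say that $\rb$ \emph{arises from} a mod $p$ eigenform if that form is killed by $\gm$. The constructions below commute with $\T$.

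Let $\cV=S_\mu(\D)$. This is a filtered $F$-crystal, whose last Hodge step is $\cW_\mu$. We put
\[\HdR=H^d_{\mathrm{dR}}(X,\cV),\qquad \Het=H^d(X_{\overline E},S_\mu(T_p\cG^\vee)).\]
The Hodge jumps of $\HdR$ lie between $\mu_{b+1}+\dots+\mu_n$ and
\[w=d+\mu_1+\dots+\mu_a,\]
and $\mathrm{Fil}^w\HdR[1/p]=M_\mu(K,\cO[1/p])$. We need two known results on $\Het$.

\begin{thm}\label{thm:coh}
\begin{enumerate}
\item Each $\Pi_\nu$ descends to $G$, with a similitude character independent of $\nu$. For some level $K_\nu$, the corresponding eigenspace in $\Het[1/p]$, for $\T$ and the Hecke algebra at $p$, is nonzero. Its constituents as a $G_E$-module are all isomorphic to $\wedge^ar_\nu\otimes\chi$, for a fixed character $\chi$.
\item At every level, $(\Het)_\gm$ is torsion free.
\end{enumerate}
\end{thm}

The descent in (1) is Clozel's; see \cite{Clo91}, \cite{CL99}, \cite{HL04}, and the account in \cite[\S VI.2]{HT01}. The Galois action is given by \cite[Theorem 1]{Kot92b}. Our normalization of the descent is the one for which (1) holds with $r_\nu$ rather than its dual.

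Part (2) follows from the theorem of Caraiani and Scholze \cite{CS17}, in the form of \cite[Theorem 1.4]{Kos21}. This says that the mod $p$ cohomology at $\gm$ is concentrated in degree $d$, provided that at some good split prime $\ell$ no ratio of two Frobenius eigenvalues of $\rb$ equals $\ell$. As the image of $\rb$ contains $\SL_n(\F_p)$, we can take $\ell\equiv1\bmod p$ with distinct eigenvalues. Nontrivial coefficients are handled by Hochschild--Serre.

\subsection{The partial Igusa tower}\label{ss:igusa}
Let $\cI\to X$ classify filtrations by $p$-divisible subgroups
\[0=\cG_0\subset\cG_1\subset\dots\subset\cG_{a-1}\subset\cG_{a+1}\subset\dots\subset\cG_n=\cG,\]
where $\cG_i$ has height $i$, the group $\cG_{a-1}$ is multiplicative, and $\cG/\cG_{a+1}$ is \'etale. Then $\cI=\varprojlim\cI_r$, where $\cI_r$ classifies such filtrations of $\cG[p^r]$. By the rigidity of multiplicative and \'etale groups, $\cI_r$ is affine and \'etale over $X$. The group
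\[\cE=\cG_{a+1}/\cG_{a-1}\]
has height $2$ and dimension $1$. We write $H$ for a local equation of its Hasse invariant, which also defines the pullback of the Hasse divisor of $X$.

Put $\cL_i=\D(\cG_i/\cG_{i-1})$ for $i\ne a,a+1$, and put $\cL_a=\omega_\cE$ and $\cL_{a+1}=\D(\cE)/\omega_\cE$. Let $\cL_\kappa=\bigotimes\cL_i^{\kappa_i}$. Evaluation at the flag gives the highest weight projection
\[\hw:\cW_\kappa\longrightarrow\cL_\kappa\quad\text{on }\cI.\]

Over $\cI^\oo$ we complete the filtration by the multiplicative part $\cG_a$ of $\cG$. Let $\cJ\to\cI^\oo$ be the $(\Z_p^\times)^n$-torsor which identifies each graded piece with $\mu_{p^\infty}$ or $\Q_p/\Z_p$. It is affine. We regard sections of $\Omega^d\otimes\cL_\kappa$ over $\cI^\oo$ as $d$-forms on $\cJ$.

For $1\le i<n$, dividing by $\cG_i[p]$ defines commuting maps $\Phi_i:\cJ\to\cJ$. For $i\ne a$ they are also defined on $\cI$. They are finite flat, because the fibre of $\Phi_i$ classifies the complements to $\cG_i[p]$ in $\cG[p]$. The map $\varphi=\Phi_a$ is the canonical lift of Frobenius. Put $\Phi=\prod_{i\ne a}\Phi_i$. We have $\Phi^*\cE=\cE$ and $\Phi^*\cL_\kappa=\cL_\kappa$. Let
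\[U=\Tr_\varphi,\qquad \Psi=\Tr_\Phi\]
be the traces on differential forms. They commute with each other and with $d$. They are integral on $d$-forms by duality, and hence in all degrees by the projection formula. We have $U\varphi^*=p^d$, and on $d$-forms $U$ reduces to the Cartier operator $C$.

We recall some Serre--Tate theory \cite{Kat81}. On $\cJ$, the bundle $\D(\cE)$ has a canonical basis $e_0\in\omega_\cE$, $e_1$, with
\[\nabla e_0=\xi\otimes e_1,\qquad\nabla e_1=0.\]
On a pro-\'etale cover, $\Omega^1$ has the basis $d\log q_{ij}$ for $i\le a<j$, and $\xi=d\log q_{a,a+1}$. The map $\Phi_l$ raises $q_{ij}$ to the $p$-th power if $i\le l<j$, and fixes it otherwise. Hence
\begin{equation}\label{eq:ST}
\varphi^*\xi=p\,\xi,\qquad\Phi^*\xi=\xi,\qquad\Phi^*\Omega^1\subset\cO_\cJ\,\xi+p\,\Omega^1.
\end{equation}

\begin{defn}
Let $\W$ be the $p$-adic completion of $\varinjlim_\Psi H^0(\cJ,\Omega^d)\otimes\cO$.
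\end{defn}

This is a torsion free $\cO$-module on which $U$ acts. A form on $\cJ$ vanishes in $\W/\varpi^s$ if and only if some power of $\Psi$ kills it modulo $\varpi^s$.

\begin{lem}\label{lem:theta}
The rule $\theta(\xi\wedge m)=dm$ defines an endomorphism of $\W$. It satisfies $U\theta=p\,\theta U$ and $\theta^p\equiv\theta\bmod p$.
\end{lem}

\begin{proof}
Every $d$-form on $\cJ$ can be written as $\xi\wedge m$. Suppose $\xi\wedge m=0$. For any $1$-form $\tau$, the form $\tau\wedge\Psi^Nm=\Psi^N(\Phi^{N*}\tau\wedge m)$ is divisible by $p^N$, by \eqref{eq:ST}. Thus
\begin{equation}\label{eq:kill}
\xi\wedge m=0\ \Longrightarrow\ \Psi^Nm\equiv0\bmod p^N .
\end{equation}
So $dm=0$ in $\W$, and $\theta$ is well defined. The identity $p\,U(\xi\wedge m)=\xi\wedge Um$ gives $p\,\theta U=U\theta$.

Modulo $p$, the same rule defines an endomorphism of the sheaf $\Omega^d/d(\xi\wedge\Omega^{d-2})$. It is locally induced by the derivation $q_{a,a+1}\partial/\partial q_{a,a+1}$, which equals its own $p$-th power. Since $\cJ$ is affine and $\Psi$ kills $d(\xi\wedge\Omega^{d-2})$ modulo $p$, the last assertion follows.
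\end{proof}

\begin{defn}
An element of $\W/\varpi^s$ has \emph{weight $\kappa$ and pole order at most $c$} if it is represented by a section $\eta$ of $\Omega^d\otimes\cL_\kappa/\varpi^s$ over $\cI^\oo$ such that $H^c\eta$ extends to $\cI$.
\end{defn}

Here we take $c$ divisible by $p^{s-1}$, so that the ideal $(H^c)$ is well defined modulo $p^s$. This ideal is invariant under $\Phi$, so $\Psi$ preserves the condition. If $\varpi^s$ divides $p$, then changing $\kappa$ by a multiple of $p-1$ only changes pole orders by a bounded amount.

\begin{lem}\label{lem:poles}
\begin{enumerate}
\item Let $z\in\W/\varpi^s$ have weight $\kappa$ and pole order at most $c$. Then $Uz$ has weight $\kappa$, and its pole order is bounded in terms of $c,s,\kappa$, independently of $K$. If $z=\varpi z'$, then $z'\in\W/\varpi^{s-1}$ has weight $\kappa$ and pole order at most $c$.
\item If $z\in\W/\varpi$ has weight $\lambda$ and pole order at most $c$, then $Uz$ has pole order at most $\lfloor c/p\rfloor+1$.
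\item If $z\in\W/\varpi$ has weight $\lambda$ and pole order at most $1$, and $\theta z=0$, then $Uz$ has no pole.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The operator $U$ is local on $\cI^\oo$, and $U(x^{p^s}\eta)\equiv x^{p^{s-1}}U\eta\bmod p^s$ for any function $x$. The map $\cI_K\to X_{K_0}$ is pro-\'etale. So, over each member of a finite affine cover of $\cI_{K_0}$, the sheaf $H^{-c}\Omega^d\otimes\cL_\kappa/p^s$ is generated over the $p^s$-th powers by a fixed finite set of sections of level $K_0$. This proves the first claim. The second holds because $H$ is not a zero divisor modulo $\varpi$.

(2) We work modulo $p$, \'etale locally on $\cI$, and adjoin $y$ with $y^{p-1}=H$. The canonical trivializations of $\cL_a$ and $\cL_{a+1}$ are $y$ and $y^{-1}$ times local generators, and those of the other $\cL_i$ are generators. As $\lambda_a-\lambda_{a+1}=-1$, the forms of weight $\lambda$ and pole order at most $c$ are therefore the
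\begin{equation}\label{eq:local}
\eta=y\,H^{-c}\sigma,\qquad\sigma\text{ a regular $d$-form on }\cI.
\end{equation}
Then $C\eta=C(y^pH^{-c-1}\sigma)=y\,C(H^{-c-1}\sigma)$. This has pole order at most $\lceil(c+1)/p\rceil=\lfloor c/p\rfloor+1$.

(3) By the Kodaira--Spencer isomorphism, $\xi=y^2\xi_0$, where $\xi_0$ is regular and nowhere zero on $\cI$. So a form $\eta$ of pole order at most $1$ can be written, on any affine chart, as $\xi\wedge y^{-p}m_0$ with $m_0$ regular.

Let $\eta$ represent $z$, and write $\eta=\xi\wedge m$ on $\cJ$. As $\theta z=0$, the form $\Psi^Nm$ is closed for some $N\ge1$. By \eqref{eq:kill}, which is local on the target of $\Phi^N$, we may compute $\Psi^Nm$ over an affine chart using any choice of $m$ on the preimage of that chart. Choosing $m=y^{-p}m_0$, we find
\[\Psi^N\eta=\xi\wedge y^{-p}m_1,\]
where $m_1=\Psi^Nm_0$ is regular and closed. The Cartier operator is multiplicative on closed forms, and $C\xi=\xi$. Hence
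\[C\Psi^N\eta=\xi\wedge y^{-1}Cm_1=y\,\xi_0\wedge Cm_1 ,\]
which has the form \eqref{eq:local} with $c=0$.
\end{proof}

\subsection{Descent to tame level}
The map $\cI_r\to X$ is not finite along the Hasse divisor, so a section over $\cI$ does not obviously give a modular form. It does after applying a power of $\Psi$.

\begin{prop}\label{prop:descent}
Let $\eta$ be a section of $\Omega^d\otimes\cL_\lambda$ over $\cI\otimes\F$. For all large $N$, there is $f_N\in M_\lambda(K,\F)$ with $\hw(f_N)=\Psi^N\eta$.
\end{prop}

\begin{proof}
We work in characteristic $p$. The section $\eta$ comes from some $\cI_r$, and we take $N\ge r$.

\emph{Construction on $X^\oo$.} At an ordinary geometric point, let $\Lambda_+$ be the character group of the multiplicative part of $\cG$, and $\Lambda_-$ the Tate module of its \'etale part. Through $d\log$, they span $\omega_\cG$ and $\omega_{\cG^\vee}=(\D/\omega)^\vee$ respectively. A point of $\cI^\oo$ is a pair of flags
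\[\langle\epsilon_a\rangle\subset\langle\epsilon_a,\epsilon_{a-1}\rangle\subset\dots\subset\Lambda_+,\qquad
\langle\epsilon_{a+1}\rangle\subset\langle\epsilon_{a+1},\epsilon_{a+2}\rangle\subset\dots\subset\Lambda_- .\]
Scale the isogeny $\cG\to\cG'$ defining $\Phi^N$ by a power of $p$, so that it is an isomorphism on $\cE$. The lattices $\Lambda'_\pm\subset\Lambda_\pm$ of $\cG'$ then have bases
\[\epsilon'_i=p^{N(a-i)}\epsilon_i\quad(i\le a),\qquad\epsilon_j'=p^{N(j-a-1)}\epsilon_j\quad(j>a).\]
Let $p_1:Y\to X^\oo$ be the finite \'etale cover classifying pairs of sublattices with these elementary divisors. Let $p_2:Y\to X^\oo$ be the finite flat map given by $\cG'$. The sublattices determine the flags modulo $p^N$, so $\eta$ is defined on $Y$.

Write $\epsilon'_{[i,j]}=\epsilon'_i\wedge\dots\wedge\epsilon_j'$, and consider the extremal vector
\[v=(\epsilon'_{[1,a]})^{\lambda_a}\,(\epsilon'_{[a+1,n]})^{-\lambda_{a+1}}\prod_{i<a}(\epsilon'_{[1,i]})^{\lambda_i-\lambda_{i+1}}\prod_{a<j<n}(\epsilon'_{[j+1,n]})^{\lambda_j-\lambda_{j+1}}\]
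of $p_2^*\cW_\lambda$. A change of the bases $\epsilon_i$ scales $v$ in the same way as the trivialization of $\cL_\lambda$. So $\eta\otimes v$ is a well-defined section of $\Omega^d_Y\otimes p_2^*\cW_\lambda$. Put
\[f_N=\Tr_{p_2}(\eta\otimes v).\]

To compute $\hw(f_N)$, pull back $p_2$ to $\cI^\oo$; that is, choose flags in $\Lambda'_\pm$. The exponents $\lambda_i-\lambda_{i+1}$ for $i\ne a$ are positive. So $\hw(v)$ vanishes unless these flags are opposite, modulo $p$, to those spanned by the $\epsilon'_{[1,i]}$ and the $\epsilon'_{[j+1,n]}$. In that case we can adapt the bases to both. Hence this open and closed part of the pullback is $\Phi^N:\cI^\oo\to\cI^\oo$, and on it $\hw(v)=1$. Thus $\hw(f_N)=\Psi^N\eta$.

\emph{Extension to $X$.} As $X$ is smooth, it is enough to show that $f_N$ is regular at each generic point of the Hasse divisor. Let $R'$ be the henselian local ring there, and $R$ its normalization in a field factor of $Y\times_{p_2}\operatorname{Frac}R'$. The trace preserves regular $d$-forms, so it suffices to show that $\eta\otimes v$ is regular on $R$.

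The map $p_1$ extends to $R$ by properness, and so does the isogeny. Thus $\cG$ and $\cG'$ have the same Newton polygon at the closed point. Removing their multiplicative and \'etale parts over $R$ leaves groups $\cE_0$ and $\cE_0'$ of height two, which are generically ordinary with supersingular reduction. Let $\bar R$ be the valuation ring of an algebraic closure of $\operatorname{Frac}R$, with valuation $\ord$. Let $(p-1)o$ and $(p-1)o'$ be the valuations of the Hasse invariants of $\cE_0$ and $\cE'_0$. We measure $\eta$ against $p_1^*\Omega_X^d\otimes\bar R$, and $v$ against $p_2^*\cW_\lambda\otimes\bar R$. It is enough to show that $\ord\eta+\ord v\ge0$.

The generic fibre of $\cE_0$ determines saturated lines $\Z_pz_\pm\subset\Lambda_\pm$. The image of $z_+$ in $\omega_{\cE_0}\subset\omega_\cG$ has order $o$, and $\Lambda_+/z_+$ gives a basis of $\omega_\cG/\omega_{\cE_0}$ over $\bar R$. So a wedge of basis vectors of $\Lambda_+$ is integral, and it has order at least $o$ if their span contains $z_+$ modulo $p$. The full wedge has order exactly $o$. The same holds for $\Lambda_-$, and for $\cG'$ with $o'$ in place of $o$.

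Let $p^{s_\pm}z_\pm$ generate $\Q_pz_\pm\cap\Lambda'_\pm$, and put $s=s_++s_-$. On the generic fibre, $p^{s_-}$ times the quasi-isogeny $\cE_0\to\cE_0'$ is an isogeny with kernel $\mu_{p^s}$. It is therefore the $s$-th power of Frobenius, and
\[o'=p^so.\]
We always have $\ord v\ge(\lambda_a-\lambda_{a+1})o'=-o'$. If $s_+>0$, then $p^{s_+}z_+$ lies in the span of $\epsilon'_1,\dots,\epsilon'_{a-1}$ modulo $p\Lambda_+'$. So $\ord\epsilon'_{[1,a-1]}\ge o'$, and this factor occurs in $v$ with exponent at least $2$. The case $s_->0$ is symmetric. Hence
\[\ord v\ge-o\ \text{ if }s=0,\qquad\ord v\ge p^so\ \text{ if }s>0.\]

Suppose first that $z_+\in\Z_p\epsilon_a+p^r\Lambda_+$ and $z_-\in\Z_p\epsilon_{a+1}+p^r\Lambda_-$. Then the filtration of $\cG[p^r]$ extends to an $\bar R$-point of $\cI_r$, with $\cE[p^r]=\cE_0[p^r]$. By \eqref{eq:local} we have $\ord\eta\ge o$, and we are done.

Otherwise $s>N-r$. Now $\eta$ is a form on a finite \'etale cover of $X^\oo$ which does not depend on $N$. So a fixed power of $H$ makes it integral over $X$, and $\ord\eta\ge-co$ with $c$ independent of $N$. We are done as soon as $p^{N-r}\ge c$.
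\end{proof}

\subsection{Hecke operators at $p$}\label{ss:hecke}
For $1\le i\le n$, consider the correspondence classifying subgroups $L\subset\cG[p]$ of order $p^i$, with $p_1$ given by $\cG$ and $p_2$ by $\cG/L$. On the generic fibre, let $T_i$ be the operator on $M_\mu$ obtained by pulling back along $p_1$, applying the map induced by $p:\cG/L\to\cG$, and taking the trace along $p_2$.

Let $f$ lie in the eigenspace of one of the $\Pi_\nu$, and let $\gamma_j$ be the Frobenius eigenvalue of valuation $k_j$ on $\Dc(r_\nu|_{\Gp})$. By the Satake isomorphism and local--global compatibility, the eigenvalue of $T_i$ on $f$ is
\begin{equation}\label{eq:satake}
\sum_{|J|=i}\alpha_J,\qquad\alpha_J=\zeta\,p^{-\binom{n-i}2}\prod_{j\notin J}\gamma_j .
\end{equation}
Here $J\subset\{1,\dots,n\}$, and the unit $\zeta$ is the eigenvalue of $T_n$. The unique term of least valuation is the one for $J=\{1,\dots,i\}$, and its valuation is $\mu_{i+1}+\dots+\mu_n$. Put
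\[J_0=\{1,\dots,a\},\qquad J_1=\{1,\dots,a-1,a+1\},\]
and define units $u,u'$ by
\[\alpha_{J_0}=p^{\mu_{a+1}+\dots+\mu_n}\,u,\qquad\alpha_{J_1}=p^{\mu_{a+1}+\dots+\mu_n}\,p^{p-1}u'.\]
Thus $u'/u=p^{1-p}\gamma_a/\gamma_{a+1}$.

\begin{prop}\label{prop:hecke}
Scale $f\ne0$ so that $\eta=\hw(f)$ is integral and nonzero modulo $\varpi$ on $\cJ$.
\begin{enumerate}
\item The form $p^cf$ is integral for some $c$ depending only on $\mu$, and $\eta$ is nonzero in $\W/\varpi$.
\item There is $\eta'\in\W$ such that
\[U\eta=u\eta+p^{p-1}\eta',\qquad U\eta'=p^{p-1}u'\eta',\qquad\theta\eta'\equiv u'\theta\eta\bmod p.\]
\end{enumerate}
\end{prop}

\begin{proof}
On $X^\oo$, the bundle $\cW_\mu$ is associated to a representation of $\GL_a(\Z_p)\times\GL_b(\Z_p)$. The translates of the highest weight functional span a sublattice of finite index in its dual. This shows that $\hw(f)\neq0$, and gives the constant $c$.

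By Serre--Tate theory, the correspondence defining $T_i$ is smooth over the ordinary locus, and both projections are finite flat. Pull it back to $\cJ$ along $p_2$. The group $\cG$ inherits from $\cG/L$ a filtration with trivialized graded pieces. The correspondence decomposes into pieces $C_J$, according to the set $J$ of graded pieces which $L$ meets. Write $[C_J]=\Tr_{p_2}p_1^*$; this is an integral operator on forms on $\cJ$, and it commutes with $d$. We obtain
\begin{equation}\label{eq:cells}
\hw(T_if)=\sum_{|J|=i}p^{\sum_{j\notin J}\mu_j}\,[C_J]\eta,\qquad[C_{\{1,\dots,i\}}]=\Tr_{\Phi_i}.
\end{equation}
Comparing with \eqref{eq:satake}, we see that $\Tr_{\Phi_i}\eta$ is a unit multiple of $\eta$ modulo $p$. This completes the proof of (1).

Now take $i=a$, and write $\eta=\xi\wedge m$. On $C_{J_1}$ the isogeny has \'etale kernel of order $p$ on $\cE$, so $p_1^*\xi=p\cdot p_2^*\xi$. Hence $[C_{J_1}]$ is divisible by $p$ on $d$-forms, and
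\[[C_{J_1}]\eta=p\,\eta_1,\qquad\eta_1=\xi\wedge[C_{J_1}]m .\]
It follows that $\theta\eta_1=[C_{J_1}]dm\equiv0\bmod p$. Divide \eqref{eq:satake} and \eqref{eq:cells} by $p^{\mu_{a+1}+\dots+\mu_n}$. All terms with $J\ne J_0,J_1$ are then divisible by $p^p$, because $\mu_{a-1}-\mu_{a+1}$ and $\mu_a-\mu_{a+2}$ are at least $p$. So
\[U\eta+p^{p-1}\eta_1\equiv(u+p^{p-1}u')\eta\bmod p^p.\]
Thus $\eta'=p^{1-p}(U-u)\eta$ is integral and congruent to $u'\eta-\eta_1$ modulo $p$. This gives the first and third formulas.

For the second, regard $f$ as a characteristic zero form of Iwahori level. The map $\hw$ carries the Iwahori operator $U_i$, divided by $p^{\mu_{i+1}+\dots+\mu_n}$, to $\Tr_{\Phi_i}$. As the $\gamma_j$ are distinct, $f$ is a sum of joint eigenvectors $f_\pi$ for $\pi\in S_n$, where $U_i$ acts on $f_\pi$ by $\alpha_{\pi\{1,\dots,i\}}$. The eigenvalue of $\Psi$ on $\hw(f_\pi)$ has positive valuation unless $\pi$ is the identity or the transposition $(a,a+1)$. So only these two terms survive in $\W[1/p]$. On them, $U$ acts by $u$ and by $p^{p-1}u'$. Hence $(U-p^{p-1}u')(U-u)\eta=0$.
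\end{proof}

\subsection{Bounds which are uniform in the level}
Let $t\in\Ac$ be Fontaine's period, and recall that $t^{p-1}\in p\Ac$.

\begin{lem}\label{lem:comp}
There is an integer $c$, independent of $K$, with the following properties.
\begin{enumerate}
\item After multiplication by $t^c$, the crystalline comparison isomorphism and its inverse are induced by $\T$-equivariant maps between $\HdR\otimes\Ac$ and $\Het\otimes\Ac$, whose composites are $t^{2c}$.
\item The torsion of $(\HdR)_\gm$ has exponent bounded in terms of $c$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Y/\Z_p$ be smooth and proper. The complex $A\Omega$ of \cite{BMS18} is obtained by applying $L\eta_{[\epsilon]-1}$ to the pro-\'etale cohomology of $\mathbb A_{\inf}$, and $[\epsilon]-1$ is a unit multiple of $t$ in $\Ac$. By \cite[Theorem 14.3]{BMS18}, we have $R\Gamma(A\Omega)\otimes\Ac=R\Gamma_{\mathrm{dR}}(Y)\otimes\Ac$. By \cite[Theorem 5.7, Lemma 6.9]{BMS18}, the natural maps from $R\Gamma(A\Omega)$ and from $R\Gamma_{\mathrm{et}}\otimes A_{\inf}$ to the pro-\'etale cohomology have cones killed by a power of $[\epsilon]-1$ which depends only on $\dim Y$. These maps induce the crystalline comparison \cite[Theorem 14.5]{BMS18}. They are functorial and \'etale local, so they commute with pullbacks and with finite \'etale traces. This proves the analogue of (1) for the cohomology of $Y$.

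Take for $Y$ a suitable power of the universal abelian scheme. Then $\HdR$ and $\Het$ are cut out of its cohomology by a fixed $\Z_p$-linear combination of endomorphisms \cite[\S III.2]{HT01}, up to a power of $p$ independent of $K$. Enlarging $c$ gives (1).

If $x\in(\HdR)_\gm$ is torsion, its image in $(\Het)_\gm\otimes\Ac$ vanishes by Theorem \ref{thm:coh}(2). So $x\otimes t^{2c}=0$. Write $t^{2c}=p^{c'}t'$ with $t'\notin p\Ac$. As $\Z_pt'$ is a direct summand of $\Ac$, we get $p^{c'}x=0$.
\end{proof}

We also write $\varphi$ for the crystalline Frobenius of $\HdR$, and for the Frobenius on $\cV$-valued forms on $X^\oo$ given by the canonical lift.

\begin{lem}\label{lem:prim}
Let $f_\nu\in M_\mu(K_\nu,\cO)$, and let $P_\nu$ be polynomials over $\cO$ of bounded degree. Suppose that $P_\nu(\varphi)[f_\nu]\in p^{m_\nu}\HdR$. Then there are $g_\nu\in H^0(X_{K_\nu}^\oo,\Omega^{d-1}\otimes\cV)$ such that
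\[P_\nu(\varphi)f_\nu\equiv\nabla g_\nu\bmod p^{m_\nu},\]
and such that, for each $s$, the pole order of $g_\nu\bmod p^s$ along the Hasse divisor is bounded independently of $\nu$.
\end{lem}

\begin{proof}
Write $X_\nu=X_{K_\nu}$ and $X_0=X_{K_0}$, and let $L$ be a power of $\det\omega$ which is very ample on $X_0$. Let $\cM$ be a coherent sheaf on $X_0$ killed by a power of $p$. We claim that there is $c_0$, independent of $\nu$, such that
\begin{equation}\label{eq:van}
H^i(X_\nu,\cM\otimes L^c)=0\qquad(i>0,\ c\ge c_0).
\end{equation}
We may assume that $p\cM=0$, and resolve $\cM$ on the left by sums of sheaves $\Omega^d\otimes L^{-j}/p$. The claim then follows from Kodaira vanishing, which holds on the special fibre of $X_\nu$ because that fibre lifts and $p>d$ \cite{DI87}.

Let $\cM^\flat$ be the quasi-coherent sheaf on $X_0$ attached to the graded module
\[\bigoplus_c\prod_\nu H^0(X_\nu,\cM\otimes L^c).\]
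If $\sigma$ is a section of a power of $L$, then the sections of $\cM^\flat$ over $\{\sigma\ne0\}$ are the sequences of sections on the $X_\nu$ whose poles along $\sigma=0$ are bounded. By \eqref{eq:van}, the functor $\cM\mapsto\cM^\flat$ is exact. Hence $\mathcal A_s=(\cO_{X_0}/p^s)^\flat$ is flat over $\cO_{X_0}/p^s$, and $\cM^\flat=\cM\otimes\mathcal A_s$ if $p^s\cM=0$. We also have
\begin{equation}\label{eq:prod}
H^i(X_0,\cM^\flat)=\prod_\nu H^i(X_\nu,\cM).
\end{equation}
Indeed, let $\sigma_j$ be sections generating $L$. The \v Cech complex of $\cM^\flat$ is the colimit over $c$ of the products over $\nu$ of the truncated Koszul complexes on the $\sigma_j^c$. For large $c$ these compute $R\Gamma(X_\nu,\cM)$ for all $\nu$ at once, by \eqref{eq:van}.

A differential operator on $\{\sigma\ne0\}$ lifts uniquely to each $X_\nu$, and preserves boundedness. So the $\mathcal A_s$ form a compatible system of crystals $\mathcal A$. A Frobenius lift on $\{\sigma\neq0\}$ also preserves boundedness: near a point of $\sigma=0$, it differs from a lift which is regular there by a Taylor series, and this series is finite modulo $p^s$. So $\mathcal A$ has a Frobenius, compatible with the projections to the $X_\nu$. By \eqref{eq:prod} and the comparison of crystalline and de Rham cohomology \cite[\S7]{BO78}, we get a $\varphi$-equivariant isomorphism of $\prod_\nu\cO$-modules
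\[H^d_{\mathrm{cris}}(X_0,\cV\otimes\mathcal A)=\prod_\nu H^d_{\mathrm{dR}}(X_\nu,\cV).\]
The hypothesis is thus an identity $(P_\nu(\varphi)[f_\nu])_\nu=(p^{m_\nu})_\nu\cdot y$ in the group on the left. Restrict it to the affine $X_0^\oo$. There the cohomology is computed by the complex of global bounded sequences of forms, with Frobenius given by the canonical lift. This gives the $g_\nu$.
\end{proof}

\section{The Main Theorem}

\subsection{The statement}
We restate Theorem \ref{thm:intro} in the notation introduced above.

\begin{thm}\label{thm:main}
Let $p$ and $G$ be as in \S\ref{ss:lift}, and let $\rb$ and $h$ satisfy the hypotheses of Theorem \ref{thm:intro}. Then there is a level $K$, hyperspecial at $p$, and a nonzero form in
\[M_\lambda(K,\F)=H^0(X_K\otimes\F,\ \Omega^d\otimes\cW_\lambda)\]
which is killed by $\gm$.
\end{thm}

\subsection{The proof}
Let $\rho$ and $\Pi_\nu$ be as in Corollary \ref{cor:lifts}, and let $K_\nu$ be as in Theorem \ref{thm:coh}. We pass to subsequences freely. The first step converts the approximate splitting of $r_\nu$ into a relation in de Rham cohomology.

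\begin{lem}\label{lem:relation}
There are nonzero forms $f_\nu\in M_\mu(K_\nu,\cO[1/p])$ in the eigenspace of $\Pi_\nu$, scaled as in Proposition \ref{prop:hecke}, and polynomials
\[P_\nu(T)=\prod_{|J|=a,\ J\ne J_1}(T-\beta_{J,\nu})\in\cO[T],\]
with the following properties. The valuation of $\beta_{J,\nu}$ is independent of $\nu$, and differs from $w-(p-1)$. For a fixed $c$ and some $m_\nu\to\infty$, the form $p^cf_\nu$ is integral and $P_\nu(\varphi)[p^cf_\nu]\in p^{m_\nu}\HdR$.
\end{lem}

\begin{proof}
By Theorem \ref{thm:coh}, the eigenspace of $\Pi_\nu$ contains a subrepresentation $V_\nu\cong\wedge^ar_\nu[1/p]\otimes\chi$. The largest and smallest Hodge--Tate weights of $\wedge^ar_\nu$ differ by $w-(\mu_{b+1}+\dots+\mu_n)$. So the largest weight of $V_\nu$ is $w$. Let $f_\nu$ span the line $\mathrm{Fil}^w\Dc(V_\nu)\subset M_\mu(K_\nu,\cO[1/p])$.

Consider an affinoid neighbourhood of $\rho$ in the space of crystalline lifts of weights $k_i$. It contains $r_\nu|_{\Gp}$ for large $\nu$. On it, $\Dc$ of the universal representation is a vector bundle with a filtration by subbundles, it commutes with specialization, and the comparison isomorphism over $B_{\max}$ holds in the family; see \cite[Th\'eor\`eme C]{BC08} and \cite[\S\S2.5--2.6]{Kis08}. After shrinking the neighbourhood, $\Dc$ has a basis $x_1,\dots,x_n$ of Frobenius eigenvectors, of slopes $k_1,\dots,k_n$.

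This gives a basis $x_J$, for $|J|=a$, of the twisted exterior power. Let $\beta_J$ be the eigenvalues, and let $\sum c_Jx_J$ generate the last Hodge step. A subscript $\nu$ denotes specialization at $r_\nu$. The slope of $x_{J_0}$ is $w$, that of $x_{J_1}$ is $w-(p-1)$, and all the others are smaller.

At $\rho$, the Hodge flag is spanned by vectors $x_i+\sum_{j>i}b_{ij}x_j$, because $\rho$ is ordinary. Moreover $b_{a,a+1}=0$, by Corollary \ref{cor:lifts}(1). The coefficient of $x_{J_1}$ in the wedge of the first $a$ of these vectors is $b_{a,a+1}$. Hence $c_{J_1}$ vanishes at $\rho$, and
\[c_{J_1,\nu}\to0.\]

We now compare lattices. Since $\wedge^a\rb$ is absolutely irreducible, the intersection of $V_\nu$ with $\Het/\mathrm{torsion}$ is homothetic to the standard lattice of $\wedge^ar_\nu\otimes\chi$. We identify the two; this lattice is a direct summand of $\Het/\mathrm{torsion}$. The matrix which expresses the $x_{J,\nu}$ in its standard basis comes from the family. So this matrix and its inverse have entries in $t^{-c}A_{\max}\otimes\cO$, for a fixed $c$. For any $c$, the set of $x\in\Q_p$ with $xt^c\in A_{\max}$ is bounded. Lemma \ref{lem:comp}(1) therefore shows that the two lattices
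\[\bigoplus_J\cO\,x_{J,\nu}\qquad\text{and}\qquad\Dc(V_\nu)\cap(\HdR/\mathrm{torsion})\]
each contain a fixed multiple of the other.

By Proposition \ref{prop:hecke}(1), it follows that $[f_\nu]$ is a bounded multiple of $\sum c_{J,\nu}x_{J,\nu}$. So $P_\nu(\varphi)[f_\nu]$ is a bounded multiple of $c_{J_1,\nu}x_{J_1,\nu}$, and it tends to zero modulo torsion. Lemma \ref{lem:comp}(2) removes the torsion, at the cost of enlarging $c$.
\end{proof}

Write $\W_\nu$ for $\W$ at level $K_\nu$. We call a sequence $z_\nu\in\W_\nu/\varpi^s$ \emph{bounded} if its terms have one fixed weight congruent to $\lambda$ modulo $p-1$, have bounded pole order, and are each killed by a power of $\gm$. By Lemma \ref{lem:poles}(1), boundedness is preserved by $U$ and by division by $\varpi$.

Let $\eta_\nu,\eta_\nu',u_\nu,u'_\nu$ be attached to $f_\nu$ by Proposition \ref{prop:hecke}. The sequence $(\eta_\nu)$ is bounded modulo every power of $\varpi$. Put
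\[\Theta=\theta^{p-1}.\]
By Lemma \ref{lem:theta}, $\Theta$ is idempotent modulo $p$, and on $\W/\varpi$ it has the same kernel as $\theta$.

\begin{lem}\label{lem:companion}
There are $e\ge0$ and $G_\nu\in\W_\nu$, bounded modulo every power of $\varpi$, such that $\Theta G_\nu\equiv\varpi^e\eta'_\nu\bmod p^{m_\nu}$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:prim} to the forms $p^cf_\nu$. Modulo $p^s$, the forms on $X^\oo$ of given pole order make up a finite $\T$-module. So we may project $g_\nu$ to its $\gm$-part. We now drop $\nu$ from the notation.

On $\cJ$, the filtration of $\cG$ gives a horizontal map $\cV\to\operatorname{Sym}^{p-2}\D(\cE)$. Its restriction to $\cW_\mu$ is $\hw(\cdot)\,e_0^{p-2}$. Let $\sum_lg_l\,e_0^{p-2-l}e_1^l$ be the image of $g$, and put $G_l=\xi\wedge g_l$. The form $P(\varphi)f$ has values in $\cW_\mu$, and its highest weight component is $P(p^{w-d}\varphi^*)\eta$. Comparing coefficients in $P(\varphi)p^cf\equiv\nabla g$, we get, modulo $p^{m}$,
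\[\theta G_0\equiv p^cP(p^{w-d}\varphi^*)\eta,\qquad\theta G_l\equiv-(p-1-l)\,G_{l-1}\quad(1\le l\le p-2).\]
So $\Theta G_{p-2}$ is congruent to a unit multiple of $p^cP(p^{w-d}\varphi^*)\eta$.

The form $G_{p-2}$ is obtained from $g$ by dividing by the Hodge filtration of $\cE$ and multiplying by the Kodaira--Spencer class. Both operations are maps of vector bundles on $\cI$. So the sequence of the $G_{p-2}$ is bounded, and its weight is obtained from $\mu$ by moving $p-1$ from position $a$ to position $a+1$.

Now apply $(U-u)U^{\deg P}$ to both sides. As $U\Theta=p^{p-1}\Theta U$, the left side becomes $\Theta$ of a bounded sequence. As $U\varphi^*=p^d$, Proposition \ref{prop:hecke} shows that the right side becomes a unit multiple of
\[p^c(U-u)\prod_{J\ne J_1}(p^w-\beta_JU)\,\eta=p^{c+p-1}\prod_{J\ne J_1}(p^w-\beta_Jp^{p-1}u')\cdot\eta'.\]
In each factor the two terms have different valuations, by Lemma \ref{lem:relation}. So the scalar is nonzero, and its valuation is independent of $\nu$.
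\end{proof}

Apply $U^j$ to this congruence. Using $U\eta'=p^{p-1}u'\eta'$ and dividing by $p^{j(p-1)}$, we find
\begin{equation}\label{eq:layers}
\Theta U^jG_\nu\equiv\varpi^e(u'_\nu)^j\eta'_\nu\bmod p^{m_\nu-j(p-1)}.
\end{equation}

Assume from now on that the theorem is false, so that $M_\lambda(K_\nu,\F)_\gm=0$ for all $\nu$.

\begin{lem}\label{lem:divide}
Let $z_\nu\in\W_\nu/\varpi^s$ be a bounded sequence.
\begin{enumerate}
\item There is $j_0$ such that, for all $\nu$ and all $j\ge j_0$, if $\Theta U^jz_\nu\equiv0\bmod\varpi$ then $U^{j+1}z_\nu\equiv0\bmod\varpi$.
\item Let $s'<s$. Suppose that, for each $j$, we have $\Theta U^jz_\nu\equiv0\bmod\varpi^{s'}$ for all large $\nu$. Then there are $j_1$ and a bounded sequence $z'_\nu\in\W_\nu/\varpi^{s-s'}$ such that $U^{j_1}z_\nu=\varpi^{s'}z_\nu'$ for all large $\nu$.
\end{enumerate}
\end{lem}

\begin{proof}
Modulo $\varpi$ we may regard $z_\nu$ as having weight $\lambda$. By Lemma \ref{lem:poles}(2), there is $j_0$ such that $U^jz_\nu$ has pole order at most $1$ for all $j\ge j_0$. If it is killed by $\Theta$, then $U^{j+1}z_\nu$ has no pole, by Lemma \ref{lem:poles}(3). By Proposition \ref{prop:descent}, it is then represented by an element of $\hw(M_\lambda(K_\nu,\F))$ which is killed by a power of $\gm$. Such an element is zero by our assumption. This proves (1). Part (2) follows by applying (1) and dividing by $\varpi$, $s'$ times.
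\end{proof}

We can now finish the proof. By Corollary \ref{cor:lifts}(2), there is an integer $\delta\ge0$ with $\varpi^{\delta+1}\mid p$ such that $u'_\nu-u_\nu$ is $\varpi^\delta$ times a unit for all large $\nu$. Put $y_\nu=\Theta\eta_\nu$.

Apply Lemma \ref{lem:divide}(2) to $(G_\nu)$, with $s'=e$ and $s=e+\delta+1$; this is allowed by \eqref{eq:layers}. We get a bounded sequence $G'_\nu$ modulo $\varpi^{\delta+1}$ with $\Theta U^jG'_\nu=(u_\nu')^{j+j_1}\eta'_\nu$. This identity, and those below, hold for each $j$ once $\nu$ is large. Modulo $p$, the operator $\Theta$ is idempotent and $\Theta\eta'_\nu=u'_\nu y_\nu$. So, after scaling $G'_\nu$ by a unit,
\[\Theta U^jG'_\nu\equiv(u_\nu')^jy_\nu,\qquad\Theta U^j\eta_\nu\equiv u_\nu^jy_\nu\bmod\varpi^{\delta+1}.\]
Since $\varpi^{\delta+1}$ divides $p$, both sequences have weight $\lambda$ modulo $\varpi^{\delta+1}$, and their difference is bounded. Apply Lemma \ref{lem:divide}(2) to this difference, with $s'=\delta$. We get an integer $j_2$ and a bounded sequence $z_\nu$ modulo $\varpi$ such that
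\[\Theta U^jz_\nu=A_\nu(j+j_2)\,y_\nu,\qquad A_\nu(l)=\frac{(u'_\nu)^l-u_\nu^l}{\varpi^\delta}.\]

Choose a large $j$ such that $l=j+j_2$ is divisible by $p(|\F|-1)$. Then $A_\nu(l)\equiv0\bmod\varpi$, while
\[A_\nu(l+1)=u'_\nu A_\nu(l)+u_\nu^l\,\frac{u'_\nu-u_\nu}{\varpi^\delta}\]
is a unit. The first fact gives $U^{j+1}z_\nu=0$, by Lemma \ref{lem:divide}(1). The second then gives $y_\nu\equiv0\bmod\varpi$ for large $\nu$.

Finally, apply Lemma \ref{lem:divide}(1) to $(\eta_\nu)$. As $U\eta_\nu\equiv u_\nu\eta_\nu$ and $\Theta\eta_\nu\equiv0$, it gives $\eta_\nu=0$ in $\W_\nu/\varpi$. This contradicts Proposition \ref{prop:hecke}(1), and Theorem \ref{thm:main} follows. \qed

\end{document}
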